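\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\def\KK{\mathbb{K}}
\def\NN{\mathbb{N}}
\def\PP{\mathcal{P}}
\def\AAA{\mathcal{A}}
\def\BB{\mathcal{B}}
\def\WW{\mathcal{W}}
\def\Lie{\mathrm{Lie}}
\def\Sym{\mathrm{Sym}}
\def\End{\mathrm{End}}
\def\Tor{\mathrm{Tor}}
\def\gr{\mathrm{gr}\,}
\def\tr{\mathrm{tr}}
\def\ini{\mathrm{in}}
\def\sgn{\mathrm{sgn}}
\def\dd{\mathfrak{d}}
\def\cc{\mathfrak{c}}
\def\pp{\mathfrak{p}}
\def\t{\otimes}

\begin{document}

\begin{frontmatter}
\title{A basis theorem over the Lie operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hilbert basis theorem for right modules over the Lie operad in characteristic zero. Say that such a module has finite rank if its Young diagrams have a bounded number of rows. We show that a finitely generated module of finite rank is noetherian, and that a finitely generated commutative algebra of finite rank in the category of right modules is noetherian and finitely presented. This solves the finite basis problem for all the varieties of Poisson algebras which satisfy the Capelli identities of some order. It also solves it for finite-dimensional Lie algebras equipped with arbitrary multilinear forms.
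\end{abstract}
\end{frontmatter}

\section*{Introduction}

A system of polynomial identities is closed under substitution, so it is a right module over an operad, and the finite basis problem asks whether such a system is finitely generated. In characteristic zero the answer is positive for associative algebras, by a theorem of A.~Kemer \cite{Kemer}. For Lie algebras the problem is open, see the survey \cite{Drensky26}. It is therefore open for Poisson algebras, since a Lie algebra is a Poisson algebra with zero product. In this paper we solve it for the varieties which satisfy the \emph{Capelli identities} of some order, that is, in which every polynomial alternating in sufficiently many variables vanishes. We do not settle the problem without this hypothesis.

The closest earlier result is due to A.~Iltyakov \cite{Iltyakov}, who proved that finite-dimensional Lie algebras, and their finite-dimensional representations, have finite bases of identities. Yu.~Razmyslov had treated $\mathfrak{sl}_2$ and its representations \cite{Razmyslov}, and A.~Krasilnikov the Lie algebras with nilpotent derived algebra (cf.\ \cite{Drensky26}). The identities of Poisson algebras were studied by D.~Farkas \cite{Farkas} and by S.~Mishchenko, V.~Petrogradsky and A.~Regev \cite{MPR}.

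The Poisson case leads to a question which goes beyond the identities of Lie algebras. Suppose that any product of $k+1$ elements is zero. Then \emph{every} right submodule of $\Sym^k(\Lie)$ is an ideal of Poisson identities. So one has to control the submodules of the tensor powers of the operad $\Lie$. Here no operation acts on a single factor: a variable sits in different factors in different monomials, and it must be replaced in all of them at once. For the commutative operad the tensor powers are noetherian, by a theorem of S.~Sam and A.~Snowden on the category of surjections \cite{SS}; see also \cite{Shchigolev,FKK}. We prove that they are noetherian for every quotient of $\Lie$ which satisfies Capelli identities. We then extend this result to commutative algebras in right modules, of which the relatively free Poisson algebras are examples.

The proof considers a counterexample all of whose proper quotients satisfy the theorem. If it has an abelian ideal, we compare a submodule with the module generated by its Fox derivatives. The discrepancy is measured by Lie algebra homology, which we show to be finitely generated. If there is no abelian ideal, the variety is generated by simple Lie algebras. We then decompose a tensor power along the surjections from the variables to the factors, and we order these surjections by their first occurrences. On the leading terms, substitution does act on each factor separately. Orderings of this kind go back to the shuffle operads of V.~Dotsenko and A.~Khoroshkin \cite{DK} and to \cite{SS}. We use a coarse one, which keeps enough symmetry to return to finitely many variables.

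\medskip
\noindent{\sc Contents}

1. Right modules of finite rank

2. Conductors and commutative algebras

3. Abelian ideals

4. Surjections and simple Lie algebras

5. The basis theorem

6. Poisson algebras and multilinear forms

7. Appendix 1: Combinatorics of the Capelli relation

8. Appendix 2: Operads without abelian ideals

\bigskip

\noindent{\bf Notation.} The ground field $\KK$ has characteristic zero. For a finite set $X$ we denote by $F$ the free Lie algebra on $X$, by $U$ the free unital associative algebra on $X$, and by $U_+$ its augmentation ideal. The algebra $U$ acts on $F$ on the right by $w\cdot x=[w,x]$. For $x\in X$ we denote by $(x)$ the ideal of $F$ generated by $x$. It is spanned by the \emph{left-normed monomials} $x\cdot u$, where $u$ is a word. We put $\pp_x=UxU$. Any $w\in U_+$ is uniquely written as $w=\sum_x x\,w_x$. For modules over operads we refer to \cite{Fresse}.

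\section{Right modules of finite rank}

We fix the terminology and we introduce the property on which the induction is carried out. It is stronger than noetherianity, because only some of the substitutions are allowed.

\subsection{Right modules}
A \emph{right module} $M$, over $\Lie$, consists of vector spaces $M[V]$, functorial in bijections of the finite set $V$, together with the operations of substituting a multilinear Lie polynomial for a variable. We write $M[n]$ when $V=\{1,\ldots,n\}$. The value of $M$ on a finite set of letters $X$ is
$$M(X)=\bigoplus_{n\geq 0} M[n]\t_{\mathbb{S}_n}(\KK X)^{\t n}.$$
An element $f\in M[n]$ and elements $w_i\in F$ give an element $f(w_1,\ldots,w_n)$ of $M(X)$. The derivations of $F$ act on $M(X)$ by the Leibniz rule. The tensor product of right modules satisfies $(M\t M')(X)=M(X)\t M'(X)$, and algebras in right modules are understood with respect to this product. Their ideals and their modules are always right modules. A \emph{finitely generated commutative algebra} is a quotient of $\Sym(\WW)$, where $\WW$ is a finite direct sum of modules $\Lie^{\t k}$, $k\geq 1$.

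\subsection{Rank}\label{rank}
We say that $M$ has \emph{rank at most $d$} if it has no nonzero element alternating in $d+1$ variables. Equivalently, the Young diagrams which occur in the $M[n]$ have at most $d$ rows. In this case we have the \emph{Capelli relation}
$$(\mathrm{C})\qquad \sum_{\sigma\in\mathbb{S}_{d+1}}\sgn(\sigma)\,
f(w_{\sigma(1)}\cdot u_1,\ldots,w_{\sigma(d+1)}\cdot u_{d+1},w_{d+2},\ldots,w_n)=0$$
for all $f\in M[n]$, $w_i\in F$ and $u_i\in U$. By Schur--Weyl duality a submodule of $M$ is determined by its value on any set of at least $d$ letters. By the Littlewood--Richardson rule a tensor product of modules of finite rank has finite rank.

\subsection{Quotients of the Lie operad}\label{quotients}
The ideals of the operad $\Lie$ are its right submodules, because $[-,z]$ is a derivation. A quotient $\PP$ of $\Lie$ encodes a variety of Lie algebras, whose free algebra on $X$ is $\PP(X)$. A finitely generated right $\PP$-module is a quotient of a finite direct sum of modules $\PP^{\t k}$.

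If $M$ has rank at most $d$, then a Lie polynomial alternating in $d+1$ variables acts on it by zero. Hence $M$ is a module over a quotient of $\Lie$ of rank at most $d$.

We denote by $\partial\PP(X)$ the quotient of $U$ by the two-sided ideal of the elements $u$ such that $y\cdot u=0$ in $\PP(X\sqcup\{y\})$. It defines an associative algebra $\partial\PP$ in right modules, with $\partial\PP[V]\cong\PP[V\sqcup\{y\}]$. It has finite rank if $\PP$ has.

\subsection{The Lie algebra $\dd$}
Let $\dd=\dd(X)$ be the Lie algebra of the derivations $D$ of $F$ such that $D(x)\in(x)$ for every $x\in X$. It is graded by $\NN^X$. Its component of degree zero is spanned by the Euler derivations, which count the occurrences of a letter. All our $\dd$-modules are assumed to be $\NN^X$-graded by the eigenvalues of the Euler derivations. In particular their submodules are graded.

Any homogeneous $g\in M(X)$ can be written as $g=\tilde g(x_1,\ldots,x_n)$, where the $x_i$ are letters and $\tilde g\in M[n]$ is invariant under the permutations which fix the sequence $(x_1,\ldots,x_n)$. We call $\tilde g$ the \emph{polarization} of $g$.

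\begin{lemma}\label{polarization}
The $\dd$-submodule generated by $g$ is spanned by the elements $\tilde g(w_1,\ldots,w_n)$ with $w_i\in(x_i)$.
\end{lemma}

\begin{proof}
This span is stable under $\dd$. Conversely, suppose that the submodule contains all such elements for which $w_j=x_j$ when $j\geq i$. Apply to one of them the derivation which sends $x_i$ to $w\in(x_i)$ and the other letters to $0$. We get elements of the same kind, plus a positive integer multiple of $\tilde g(w_1,\ldots,w_{i-1},w,x_{i+1},\ldots,x_n)$. The result follows by induction on $i$.
\end{proof}

\subsection{Good operads}
A quotient $\PP$ of $\Lie$ is called \emph{good} if it has finite rank and if $\PP(X)^{\t k}$ is a noetherian $\dd(X)$-module for every finite set $X$ and every $k\geq0$. The zero operad is good.

\begin{prop}\label{goodfg}
If $\PP=\Lie/I$ is good, then the finitely generated right $\PP$-modules are noetherian, and the right module $I$ is finitely generated.
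\end{prop}

\begin{proof}
The first assertion follows from \ref{rank} and \ref{quotients}. By Hopf's formula $(I\cap[\Lie,\Lie])/[I,\Lie]$ is the second homology of the Lie algebra $\PP$. So it is a subquotient of $\PP^{\t2}$, and it is finitely generated. Hence $I/[I,\Lie]$ is finitely generated. Any element of $[I,\Lie]$ lies in the submodule generated by the elements of $I$ of smaller arity, so $I$ is finitely generated.
\end{proof}

\section{Conductors and commutative algebras}

In this section the set $X$ is fixed. We show that noetherianity is preserved when we tensor with a commutative algebra of finite rank. The statements involve an auxiliary module $Q$, so that they can be applied to several tensor factors in turn.

\subsection{Modules with operators}
A \emph{$\dd$-algebra} is a unital associative algebra $\Lambda$ on which $\dd$ acts by derivations. A \emph{$(\Lambda,\dd)$-module} is a left $\Lambda$-module with a compatible action of $\dd$. It is a module over the smash product $\Lambda\#U(\dd)$. The tensor product of a $(\Lambda',\dd)$-module and a $(\Lambda,\dd)$-module is a $(\Lambda'\t\Lambda,\dd)$-module, with $\dd$ acting diagonally.

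\begin{lemma}\label{coefficients}
Let $R$ be a commutative $\dd$-algebra of finite type over $\KK$, and let $G$ be an $(R,\dd)$-module which is finitely generated over $R$. If $Q$ is a noetherian $(\Lambda,\dd)$-module, then $G\t Q$ is a noetherian $(R\t\Lambda,\dd)$-module.
\end{lemma}

\begin{proof}
Order $\NN^X$ lexicographically. The initial term of a homogeneous element of $G\t Q$ is its component of smallest degree in $G$. For a submodule $N$, let $\ini(N)$ be the span of the initial terms of its homogeneous elements. It is bigraded and stable under $R\t\Lambda$. It is also stable under $1\t D$ for every homogeneous $D\in\dd$: either $D\t1$ raises the degree in $G$, or $D$ is a combination of Euler derivations.

So $\ini(N)$ is a submodule of $G\t Q$ over the ordinary tensor product $R\t(\Lambda\#U(\dd))$. For this structure $G\t Q$ is a quotient of a finite sum of polynomial modules $Q[t_1,\ldots,t_s]$, and it is noetherian by Hilbert's basis theorem. Finally, if $N\subset N'$ and $\ini(N)=\ini(N')$, then $N=N'$, since each degree has only finitely many decompositions in $\NN^X$.
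\end{proof}

\begin{lemma}\label{conductor}
Let $C$ and $R$ be $\dd$-subalgebras of a $\dd$-algebra, with $R$ central and of finite type, and with $RC$ finitely generated over $R$. Let $\cc$ be a $\dd$-stable ideal of $R$ contained in $C$, and let $Q$ be a noetherian $(\Lambda,\dd)$-module. If $(C/\cc^jC)\t Q$ is a noetherian $(C\t\Lambda,\dd)$-module for all $j\geq 1$, then so is $C\t Q$.
\end{lemma}

\begin{proof}
Let $(N_i)$ be an ascending chain of submodules of $C\t Q$, with union $N$. By Lemma \ref{coefficients} we have $RN_i=RN$ in $RC\t Q$ for large $i$. For such $i$ we get $\cc RN=\cc N_i\subset N_i$.

We now follow the proof of the Artin--Rees lemma. Apply Lemma \ref{coefficients} to the Rees algebra $\bigoplus_j\cc^j$ and to its module $\bigoplus_j\cc^jRC$. It shows that $\bigoplus_j\big(RN\cap(\cc^jRC\t Q)\big)$ is generated over the Rees algebra by finitely many of its summands. Hence, for some $j\geq1$ and all large $i$,
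$$N\cap(\cc^jC\t Q)\subset\cc RN\subset N_i .$$
The images of the $N_i$ in $(C/\cc^jC)\t Q$ are eventually constant, so the chain is stationary.
\end{proof}

\subsection{Stable modules}
Let $\PP$ be a quotient of $\Lie$ and let $L=\PP(X)$. A $(\Lambda,\dd)$-module $Q$ is called \emph{$L$-stable} if $L^{\t k}\t Q$ is a noetherian $(\Lambda,\dd)$-module for all $k\geq0$. The modules $L^{\t k}\t Q$ are then $L$-stable as well. If $\PP$ is good, then $\KK$ is $L$-stable.

\begin{prop}\label{hilbert}
Let $\AAA$ be a finitely generated commutative algebra of finite rank in right $\PP$-modules. If $Q$ is an $L$-stable $(\Lambda,\dd)$-module, then $\AAA(X)\t Q$ is an $L$-stable $(\AAA(X)\t\Lambda,\dd)$-module.
\end{prop}

\begin{proof}
We may suppose that $Q\neq0$. Let $d$ bound the rank of $\AAA$ and let $\xi_j\in\AAA[k_j]$ be its generators. Then $\AAA(X)=S/J_0$, where $S=\Sym(W)$ and $W=\bigoplus_jL^{\t k_j}$. We consider the $\dd$-stable ideals $J$ of $S$ which contain $J_0$. We call $J$ \emph{admissible} if $(S/J)\t Q$ is $L$-stable over $S\t\Lambda$.

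\smallskip
\emph{Step 1: an admissible ideal is finitely generated as an $(S,\dd)$-module.} We may suppose that $J\subset S_+$. Since $Q\neq0$, the $(S,\dd)$-module $(S/J)\t W$ is noetherian. The Koszul complex shows that $J/S_+J=\Tor_1^S(S/J,\KK)$ is a subquotient of it. So $J/S_+J$ is finitely generated over $\dd$, and we conclude by induction on the degree.

\smallskip
Suppose that $J_0$ is not admissible. By Step 1 the union of a chain of non-admissible ideals is not admissible. So there is a maximal non-admissible ideal $J$. As in I.~Cohen's criterion for noetherian rings, we show that it is prime.

\smallskip
\emph{Step 2: if $J_1,J_2$ are $\dd$-stable ideals strictly containing $J$, then $J_1J_2\not\subset J$.} Both ideals are admissible. By Step 1, $J_1=SW'$ for a $\dd$-submodule $W'$ of a finite sum of tensor powers of $L$. If $J_1J_2\subset J$, then $J_1/J$ is a quotient of $(S/J_2)\t W'$. Then both $(J_1/J)\t Q$ and $(S/J_1)\t Q$ are $L$-stable, and $J$ is admissible, a contradiction.

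\smallskip
\emph{Step 3: $J$ is prime.} We use two standard facts about a derivation $D$ of a commutative $\mathbb{Q}$-algebra \cite[Chapter I]{Kaplansky}. The radical of a $D$-stable ideal is $D$-stable, and a $D$-stable radical ideal which contains $ab$ contains $aD(b)$.

Suppose that $\sqrt J\neq J$. By Step 1 and Lemma \ref{polarization}, the ideal $\sqrt J$ is generated by the elements $\tilde g(w_1,\ldots,w_n)$, where $g=\tilde g(x_1,\ldots,x_n)$ runs through a finite set and $w_i$ is any left-normed monomial beginning with $x_i$. Call such an element \emph{short} if all the $w_i$ have length at most $d$. There are finitely many short elements, and they are nilpotent modulo $J$. By Lemma \ref{concentration} of Appendix 1, applied to $\AAA$, a product of $m$ generators is congruent modulo $J_0$ to a linear combination of products of $m$ generators, of which all but $d\,\#X$ are short. Hence $(\sqrt J)^m\subset J$ for large $m$, which contradicts Step 2. So $J$ is radical. If $ab\in J$, the product of the $\dd$-stable ideals generated by $a$ and $b$ lies in $J$. By Step 2, $a$ or $b$ lies in $J$.

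\smallskip
\emph{Step 4: a conductor.} Let $A=S/J$ and let $E$ be its field of fractions. Consider all the linear maps $\varphi:F\to A$ of the form
$$\varphi(v)=\xi_j(w_1,\ldots,v\cdot u,\ldots,w_{k_j}),\qquad w_i\in F,\ u\in U.$$
Let $G$ be the quotient of $E\t F$ by the intersection of the kernels of their $E$-linear extensions. It is a right $U$-module, and each $\xi_j$ induces an $E$-multilinear form on $G$. The relation (C), applied to a product of $d+1$ generators of $\AAA$, says that all the determinants $\det(\varphi_s(v_t))$ of size $d+1$ vanish. So $r=\dim_EG$ is at most $d$. It is positive, since $A=\KK$ would make $J$ admissible.

Let $\cc$ be the ideal of $A$ generated by the determinants $\Delta(v_1,\ldots,v_r)=\det(\varphi_s(v_t))$ of size $r$, with $v_t\in F$. It is nonzero. It is $\dd$-stable, because $D\circ\varphi-\varphi\circ D$ is a sum of maps of the same form as $\varphi$. We now use the classical way of absorbing traces in alternating polynomials \cite{Razmyslov,Zubrilin}. Since $\Delta$ is an alternating form of top degree on $G$, we have
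$$\sum_{t=1}^r\Delta(v_1,\ldots,v_t\cdot u,\ldots,v_r)=\tr_G(u)\,\Delta(v_1,\ldots,v_r).$$
Hence $\tr_G(u)\,\cc\subset\cc$. Applying $D\in\dd$ to this equality we get $D(\tr_G(u))=\tr_G(Du)$.

Let $T\subset E$ be the algebra generated by these traces. For finitely many generic $r\times r$ matrices, the algebra generated by the traces of their products is of finite type, and these products span a finitely generated module over it \cite{Procesi}. So $T$ is of finite type, and the image of $F=X\cdot U$ in $G$ spans a finitely generated $T$-module. Therefore the $\dd$-algebra $R=TA$ is generated by $T$ and finitely many values of the forms $\xi_j$. It is of finite type and $\cc$ is an ideal of $R$.

By the maximality of $J$, the modules $(A/\cc^j)\t Q$ are $L$-stable. Lemma \ref{conductor}, applied to $C=A$ and to each $L^{\t k}\t Q$, shows that $J$ is admissible. This contradiction proves the proposition.
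\end{proof}

\begin{cor}\label{enveloping}
Let $\BB$ be a quotient algebra of finite rank of the enveloping algebra $U(\PP)$, let $B=\BB(X)$, and let $Q$ be an $L$-stable $(\Lambda,\dd)$-module.
\begin{enumerate}
\item The $(B\t\Lambda,\dd)$-module $B\t Q$ is $L$-stable.
\item For any submodule $S$ of $B\t Q$, the Lie algebra homology $H_i(L,S)$ is a noetherian $(\Lambda,\dd)$-module for all $i$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $B_m$ be the span of the products of at most $m$ elements of $L$. This filtration is $\dd$-stable and finite in each degree. The algebra $\gr\BB$ is a quotient of $\Sym(\PP)$ of finite rank, so $\gr B\t Q$ is $L$-stable by Proposition \ref{hilbert}. Passing from a submodule to its associated graded module gives (1).

Give $S$ the induced filtration and filter the Chevalley--Eilenberg complex by the subspaces $\bigwedge^iL\t S_{m-i}$. The associated graded complex is the Koszul complex of the $\Sym(L)$-module $\gr S$. Its homology in degree $i$ is a subquotient of the noetherian module $\bigwedge^iL\t\gr B\t Q$, and it is killed by $L\subset\Sym(L)$. So it is noetherian over $(\Lambda,\dd)$. Since $\gr H_i(L,S)$ is a subquotient of it, we get (2).
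\end{proof}

\section{Abelian ideals}

In this section $\PP$ is a quotient of $\Lie$ of finite rank and $\mathfrak a$ is an ideal of $\PP$ such that $[\mathfrak a,\mathfrak a]=0$. We show that $\PP$ is good if $\PP/\mathfrak a$ is good. We first let the derivations with values in $\mathfrak a$ act on each tensor factor separately. Then we come back to the diagonal action by averaging.

\subsection{The relation module}\label{relation}
Fix $X$. Let $L=(\PP/\mathfrak a)(X)$ and let $I$ be the kernel of $F\to L$. Let $\BB$ be the quotient of $\partial\PP$ by the two-sided ideal generated by $\mathfrak a$, and let $B=\BB(X)$. The algebra $\BB$ is a quotient of $U(\PP/\mathfrak a)$ of finite rank, and the $\dd$-module $\mathfrak a(X)$ is a quotient of
$$Y=(I/[I,I])\t_{U(L)}B .$$
We have the classical exact sequence of right $U(L)$-modules
$$0\to I/[I,I]\to U_+\t_UU(L)\to U(L)\to\KK\to0 ,$$
whose first map is $w\mapsto w\t1$. It is compatible with the action of $\dd$. It gives an exact sequence
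$$0\to H_2(L,B)\to Y\to U_+\t_UB ,$$
and, for any left $U(L)$-module $S$, a natural isomorphism
$$H_1(L,S)\cong\ker(U_+\t_US\to S)/(I\t S).$$
Here and below $I\t S$ denotes the span of the elements $w\t s$, $w\in I$, in the space $U_+\t_US=\bigoplus_x x\t S$.

Let $\dd_I$ be the ideal of $\dd$ made of the derivations which send $X$ into $I$. It acts by zero on $L$ and on $B$. On $I/[I,I]$ it acts by $D(w)=\sum_xD(x)\cdot w_x$. So, on $Y$, the composite of $D,D'\in\dd_I$ is the action of the element of $\dd_I$ which sends $x$ to $D(D'x)$. Hence the scalars and the image of $\dd_I$ span a subalgebra $\mathcal E$ of $\End(Y)$. It is a $\dd$-algebra under the commutator, and $Y$ is an $(\mathcal E,\dd)$-module.

\begin{prop}\label{fox}
If $Q$ is an $L$-stable $(\Lambda,\dd)$-module, then $Y\t Q$ is an $L$-stable $(\mathcal E\t\Lambda,\dd)$-module.
\end{prop}

\begin{proof}
Since we may replace $Q$ by $L^{\t k}\t Q$, it suffices to prove that $Y\t Q$ is noetherian. Its submodule $H_2(L,B)\t Q$ is noetherian by Corollary \ref{enveloping}. So it suffices to consider the submodules $N$ of the image of $Y\t Q$ in $U_+\t_U(B\t Q)$. An element of $N$ has the form $n=\sum_xx\t n_x$, with $\sum_xx\,n_x=0$. Let $N_x\subset B\t Q$ be the space of the components $n_x$, and put
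$$S^0=\sum_x\pp_xN_x,\qquad S_x=BN_x+S^0 .$$
These are $B\t\Lambda$-submodules and $\pp_xS_x\subset S^0$. For $D\in\dd$ we have
$$(Dn)_x=D(n_x)+\sum_{z\in X}(Dz)_x\,n_z ,$$
and $(Dz)_x\in\pp_z$ when $z\neq x$. So $D(N_x)\subset S_x$, and it follows that $S^0$ and the $S_x$ are $\dd$-stable. We introduce the $(\Lambda,\dd)$-modules
\begin{gather*}
T=\sum_x\pp_x\t S_x=\bigoplus_xx\t S_x,\qquad T^0=\bigoplus_xx\t S^0,\\
N^+=\ker(T\to B\t Q),\qquad N^-=\sum_x\big(I\cap(x)\big)\t S_x .
\end{gather*}

We claim that $N^-\subset N\subset N^+$. The second inclusion is clear. For $w\in I\cap(x)$, the derivation which sends $x$ to $w$ and the other letters to $0$ defines an element of $\mathcal E$, which maps $n$ to $w\t n_x$. So $w\t n_x\in N$. Since $I$ acts by zero on $B$, we have $w\t us=(w\cdot u)\t s$ for $w\in I$ and $u\in U$. Moreover $w\cdot u\in I\cap(x)$ as soon as $w\in(x)$ or $u\in\pp_x$. This proves the first inclusion.

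We claim next that $N^+/N^-$ is a noetherian $(\Lambda,\dd)$-module. Since $I=\sum_xI\cap(x)$, the module $N^-$ contains $I\t S^0$. So the image of $N^+\cap T^0$ in $N^+/N^-$ is a quotient of $H_1(L,S^0)$, which is noetherian by Corollary \ref{enveloping}. The quotient of $N^+/N^-$ by this image embeds in $T/(N^-+T^0)$. As $B\t Q$ is noetherian, there is an $m$ such that $S_x=BW_x$ for all $x$, where $W_x=S_x\cap(B_m\t Q)$. Consider the natural morphism
$$\bigoplus_x\frac{(x)}{I\cap(x)}\t_{\KK} W_x\longrightarrow T/(N^-+T^0).$$
It is surjective: indeed $x\cdot u-xu\in U_+\pp_x$, so that $x\t us\equiv(x\cdot u)\t s$ modulo $T^0$ for $s\in S_x$. Its source is a submodule of a finite sum of copies of $L\t B_m\t Q$, which is noetherian because $Q$ is $L$-stable. The claim is proved.

Along an ascending chain of submodules $N$, the modules $S^0$ and $S_x$ are eventually constant, by Corollary \ref{enveloping}. From then on the chain lies between fixed modules $N^-$ and $N^+$, so it is stationary.
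\end{proof}

The next lemma is well known, cf.\ \cite{FarkasSnider}.

\begin{lemma}\label{averaging}
Let a finite group $H$ act on a $\KK$-algebra $\Gamma$. Any noetherian $\Gamma$-module $M$ is noetherian over $\Gamma^H$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on $\bigoplus_{h\in H}M$ by $\gamma(m_h)=(h(\gamma)m_h)$. This module is noetherian. To a $\Gamma^H$-submodule $N$ of $M$ associate the $\Gamma$-submodule generated by the diagonal copy of $N$. Its image under $(m_h)\mapsto\sum_hm_h$ is $N$. So this assignment is strictly increasing.
\end{proof}

\begin{prop}\label{abelian}
If $\PP/\mathfrak a$ is good, then $\PP$ is good.
\end{prop}

\begin{proof}
A tensor power of $\PP(X)$ has a finite filtration whose factors are quotients of modules $M=Y^{\t b}\t L^{\t k}$. Applying Proposition \ref{fox} $b$ times, starting from $Q=\KK$, we see that $M$ is noetherian over $\mathcal E^{\t b}\#U(\dd)$. By Lemma \ref{averaging} it is noetherian over $(\mathcal E^{\t b})^{\mathbb{S}_b}\#U(\dd)$.

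The algebra of symmetric tensors is spanned by the elements $e^{\t b}$. By Newton's formulas it is generated by the sums $\sum_i1\t\cdots\t e\t\cdots\t1$, for $e\in\mathcal E$. Up to a scalar summand, such a sum acts on $M$ as an element of $\dd_I$. Hence every $\dd$-submodule of $M$ is stable under the symmetric tensors, and $M$ is noetherian over $\dd$.
\end{proof}

\section{Surjections and simple Lie algebras}

For the variety of a simple Lie algebra the derivations are not closed under composition, so averaging is no longer available. We separate the tensor factors by ordering the variables. The price to pay is a larger set of letters.

\subsection{The type of a map}
Let $V$ be a finite totally ordered set, and let $t:V\to\{0,1,\ldots,a\}$ be a map whose image contains $1,\ldots,a$. We say that $v$ \emph{opens} $j\geq1$ if $v=\min t^{-1}(j)$. The \emph{type} of $t$ is the word $\tau_t$, indexed by $V$, whose letter at $v$ is $j$ if $v$ opens $j$, and $0$ if $v$ opens nothing. We order the types lexicographically. A type $\tau$ has $a$ nonzero letters, whose positions we call the \emph{marks}. They cut the other elements of $V$ into $a+1$ \emph{segments}, possibly empty, numbered from $0$ to $a$.

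\textsf{Example:} for $t=(0,2,0,2,1,2,1)$ we get $\tau_t=(0,2,0,0,1,0,0)$. The marks are $2$ and $5$, and the segments are $\{1\}$, $\{3,4\}$, $\{6,7\}$.

\begin{lemma}\label{types}
Let $\tau$ be a type on $V$.
\begin{enumerate}
\item Each of the conditions $\tau_t=\tau$ and $\tau_t>\tau$ is unchanged when the elements of the segments of $\tau$ are reordered within their segments.
\item Insert new elements anywhere in $V$ and fix $v\in V$. Extend $t$ to $t'$ by giving them the value $t(v)$, and extend $\tau$ to $\tau'$ by zeros. If $\tau_t>\tau$, then $\tau_{t'}>\tau'$. If $\tau_t=\tau$, then $\tau_{t'}\geq\tau'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\tau_t$ and $\tau$ agree before a given segment. If $t$ takes a new nonzero value on this segment, then $\tau_t>\tau$, whatever its order. If not, the two words agree on the segment, and the letter of $\tau_t$ at the next mark does not depend on the order.

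(2) Let $q$ be the first position where $\tau_t$ and $\tau$ differ, or $q=\infty$ if they are equal. Suppose that a new element smaller than $q$ opens a value of $t'$. Then the first such element is the first position where $\tau_{t'}$ and $\tau'$ differ, and $\tau'$ is zero there. So $\tau_{t'}>\tau'$. Otherwise, up to and including $q$, the word $\tau_{t'}$ is $\tau_t$ extended by zeros, and the comparison is unchanged.
\end{proof}

\begin{prop}\label{shuffle}
Let $\PP_1$ be a quotient of $\Lie$ and let $M'$ be a right module, both of finite rank. Suppose that, for every finite set $X'$, the module $\partial\PP_1(X')^{\t a}\t M'(X')$ is noetherian over $\big(\partial\PP_1(X')^{\t a},\dd(X')\big)$. Then $\PP_1(X)^{\t a}\t M'(X)$ is a noetherian $\dd(X)$-module for every finite set $X$.
\end{prop}

\begin{proof}
Put $M=\PP_1^{\t a}\t M'$ and $M^\circ=(\partial\PP_1)^{\t a}\t M'$. Let $N$ be a $\dd$-submodule of $M(X)$. For a finite set $V$ and a coloring $\gamma:V\to X$, let $N[V,\gamma]$ be the space of the $f\in M[V]$ such that $f\big((w_v)_{v\in V}\big)\in N$ whenever $w_v\in(\gamma(v))$ for all $v$. By Lemma \ref{polarization} these spaces determine $N$. They are stable under the bijections which preserve the colors. They are also stable under the \emph{insertions} $v\mapsto v\cdot u$, where $u$ is a multilinear word in new variables of arbitrary colors.

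We have $M[V]=\bigoplus_tM_t$, where
$$M_t=\PP_1[t^{-1}(1)]\t\cdots\t\PP_1[t^{-1}(a)]\t M'[t^{-1}(0)].$$
Choose an order on $V$ and a type $\tau$. Let $M_\tau$ be the sum of the $M_t$ with $\tau_t=\tau$. Let $\ini_\tau N[V,\gamma]\subset M_\tau$ be the space of the components of type $\tau$ of those elements of $N[V,\gamma]$ which have no component of smaller type.

Let $V^\circ$ be the complement of the marks. In $M_\tau$ the $j$th factor contains a known mark $y_j$, so its elements are uniquely written as $y_j\cdot b$ with $b\in\partial\PP_1$. This identifies $M_\tau$ with a direct summand of $M^\circ[V^\circ]$. Its complement is the sum of the components in which, for some $j$, the $j$th factor contains a variable smaller than $y_j$. Let $\pi:M^\circ[V^\circ]\to M_\tau$ be the projection.

Let $\kappa$ be the sequence of the letters of $\tau$ at the marks, together with the colors of the marks. There are finitely many possible $\kappa$. We give $v\in V^\circ$ the color $\gamma^\circ(v)=(\gamma(v),l)\in X\times\{0,\ldots,a\}$, where $l$ is the number of its segment. We define
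$$N^\kappa[V^\circ,\gamma^\circ]=\pi^{-1}\big(\ini_\tau N[V,\gamma]\big)\subset M^\circ[V^\circ].$$
Any triple $(\kappa,V^\circ,\gamma^\circ)$ determines $(V,\gamma,\tau)$ up to the order within the segments. By Lemma \ref{types}(1) the space just defined does not depend on this order. So the family $N^\kappa$ is stable under the bijections which preserve the new colors.

Now perform an insertion $v\mapsto v\cdot u$ in $N[V,\gamma]$, placing the new variables in arbitrary segments. By Lemma \ref{types}(2) the components of type larger than $\tau$ remain of larger type, and no component of smaller type appears. So the new component of type $\tau'$ is obtained from the old component of type $\tau$ by the insertion, followed by $\pi$. If $v\in V^\circ$, this is an insertion in $M^\circ$. If $v=y_j$, it is the left multiplication by $u$ in the $j$th factor of $M^\circ$. Both operations preserve the kernels of the projections $\pi$. Therefore $N^\kappa$ is stable under insertions and under left multiplication in each of the $a$ factors.

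Let $X'$ consist of $e$ letters of each color in $X\times\{0,\ldots,a\}$, where $e$ bounds the rank of $M^\circ$. Let $N^\kappa(X')$ be spanned by the elements of $N^\kappa$ in which each variable is replaced by a letter of its color. By the previous paragraph it is a $\big(\partial\PP_1(X')^{\t a},\dd(X')\big)$-submodule of $M^\circ(X')$. By Schur--Weyl duality, applied to each color, it determines the family $N^\kappa$.

Along an ascending chain of submodules $N$, the finitely many modules $N^\kappa(X')$ are eventually constant. From then on all the spaces $\ini_\tau N[V,\gamma]$ are constant. So are the spaces $N[V,\gamma]$, and so is $N$.
\end{proof}

\subsection{Generic operators}\label{generic}
Let $\mathfrak s$ be a split simple Lie algebra of dimension $m$ over $\KK$, and let $\PP_1$ be the quotient of $\Lie$ by its identities. We identify $\PP_1(X)$ with a space of polynomial maps $\mathfrak s^X\to\mathfrak s$, and $B=\partial\PP_1(X)$ with an algebra of polynomial maps $\mathfrak s^X\to\End(\mathfrak s)$. The Lie algebra $\dd$ acts on all such maps by vector fields. Let $R$ be the $\dd$-algebra generated by the traces of the elements of $B$. As recalled in the proof of Proposition \ref{hilbert}, it is of finite type and $RB$ is finitely generated over $R$.

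By a theorem of Razmyslov, there is a multilinear associative polynomial $h$, alternating in its first $m^2$ variables, whose values on $m\times m$ matrices are scalar and not all zero \cite[\S1.4]{Rowen}. Let $\cc\subset B$ be the span of its values on $B$. A scalar matrix $c$ is equal to $\tr(c)/m$, so $\cc\subset R$. We have
$$\sum_{i=1}^{m^2}h(b_1,\ldots,bb_i,\ldots)=m\,\tr(b)\,h(b_1,\ldots,b_i,\ldots),$$
so $\cc$ is an ideal of $R$. It is stable under substitutions and derivations. In particular $B_{(j)}=B/\cc^jB$ is the value on $X$ of a quotient algebra $\BB_{(j)}$ of $\partial\PP_1$. The adjoint representation is absolutely irreducible, so $\cc\neq0$ when $\#X\geq m$, by Burnside's theorem.

\begin{prop}\label{simple}
Let $\PP$ be the quotient of $\Lie$ by the identities common to finitely many split simple Lie algebras. If all the proper quotients of $\PP$ are good, then $\PP$ is good.
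\end{prop}

\begin{proof}
Choose a minimal list of simple Lie algebras defining $\PP$. Let $\mathfrak s$ be one of them, with the notation of \ref{generic}. Let $\mathfrak b\subset\PP$ be the ideal of the identities common to the others, and $\mathfrak b=\PP$ if there are no others. Then $\mathfrak b\neq0$, and $\PP$ embeds in $\PP_1\oplus\PP'$, where $\PP'=\PP/\mathfrak b$. By Proposition \ref{shuffle} it suffices to prove that, for every $X$ and all $i,l,k\geq0$, $j\geq1$, the module
$$B^{\t i}\t B_{(j)}^{\t l}\t\PP'(X)^{\t k}$$
is noetherian over $(B^{\t(i+l)},\dd)$. We use induction on $i$.

Let $\mathfrak e$ be the intersection of $\mathfrak b$ with the kernel of $\PP\to\BB_{(j)}$. This ideal is nonzero. Indeed, on a large enough set of letters, take a nonzero $w\in\mathfrak b$ and an element $u\in U$ which lifts a nonzero $c\in\cc^j$. The image $\bar w$ of $w$ in $\PP_1$ is nonzero, and the image of $w\cdot u$ is $c\bar w\neq0$. The adjoint operator of $c\bar w$ lies in $\cc^jB$, so $w\cdot u\in\mathfrak e$. Hence $\PP/\mathfrak e$ is good. Now $\PP'$ is a quotient of $\PP/\mathfrak e$, and $\BB_{(j)}$ is a quotient of $U(\PP/\mathfrak e)$ of finite rank. The case $i=0$ follows by applying Corollary \ref{enveloping}(1) $l$ times.

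For $i>0$ put $Q=B^{\t(i-1)}\t B_{(j)}^{\t l}\t\PP'(X)^{\t k}$. It is noetherian by the induction hypothesis. So is $B_{(j')}\t Q$ for every $j'$, since it is a quotient of the module with parameters $i-1$, $l+1$, $k$ and $\max(j,j')$. By Lemma \ref{conductor}, $B\t Q$ is noetherian.
\end{proof}

\section{The basis theorem}

We put together the two preceding sections. The only additional ingredient is the description, given in Appendix 2, of the operads of finite rank which have no abelian ideal.

\begin{thm}\label{allgood}
Every quotient of $\Lie$ of finite rank is good. Consequently, every finitely generated right module of finite rank is noetherian.
\end{thm}

\begin{proof}
Suppose that $\Lie/I_0$ has finite rank and is not good. Consider the ideals $I\supset I_0$ such that $\Lie/I$ is not good. The union of a chain of such ideals is again such an ideal: otherwise it would be finitely generated by Proposition \ref{goodfg}, hence equal to a member of the chain. So there is a maximal one, $I$. The operad $\PP=\Lie/I$ is not good, while its proper quotients are good.

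By Proposition \ref{abelian}, $\PP$ has no nonzero abelian ideal. By Proposition \ref{semiprime} it is defined by the identities of finitely many split simple Lie algebras. By Proposition \ref{simple} it is good, a contradiction. The second assertion follows from \ref{quotients} and Proposition \ref{goodfg}.
\end{proof}

\begin{thm}\label{basis}
Let $\AAA=\Sym(\WW)/J$ be a finitely generated commutative algebra of finite rank in right modules. Then every finitely generated $\AAA$-module of finite rank is noetherian, and the ideal $J$ is finitely generated.
\end{thm}

\begin{proof}
Let $M$ be such a module. By \ref{quotients}, both $\AAA$ and $M$ are right modules over an operad $\PP=\Lie/I$ of finite rank, which is good by Theorem \ref{allgood}. The module $M$ is a quotient of a finite sum of modules $\AAA\t\PP^{\t k}$. These have finite rank, and their values on any finite set are noetherian by Proposition \ref{hilbert}, applied to $Q=\KK$. So they are noetherian, and so is $M$.

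Let $\overline\WW$ be obtained from $\WW$ by replacing $\Lie$ with $\PP$. Since $I$ is finitely generated, so is the kernel of $\Sym(\WW)\to\Sym(\overline\WW)$. It remains to consider the kernel $\bar J$ of $\Sym(\overline\WW)\to\AAA$, and we may suppose that $\AAA\neq0$. By the Koszul complex, $\bar J/\overline\WW\bar J$ is a subquotient of the noetherian $\AAA$-module $\AAA\t\overline\WW$. Hence it is finitely generated, and so is $\bar J$, by induction on the arity.
\end{proof}

\section{Poisson algebras and multilinear forms}

We translate Theorem \ref{basis} into the language of polynomial identities.

\subsection{Poisson identities}
The free Poisson algebra on $X$ is $\Sym(F)$, or its augmentation ideal if no unit is required. The multilinear identities of a variety of Poisson algebras form an ideal $J$ of the commutative algebra $\Sym(\Lie)$ in right modules. The variety \emph{satisfies the Capelli identities of order $d+1$} if every multilinear Poisson polynomial alternating in $d+1$ variables lies in $J$. It means that $\Sym(\Lie)/J$ has rank at most $d$.

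\begin{thm}\label{poisson}
Every variety of Poisson algebras over $\KK$ which satisfies the Capelli identities of some order has a finite basis of identities, and so have all its subvarieties.
\end{thm}

\begin{proof}
In characteristic zero a variety is defined by its multilinear identities. By Theorem \ref{basis} they are all obtained from finitely many of them by substitutions of Lie polynomials, multiplications and linear combinations. The hypothesis is inherited by the subvarieties.
\end{proof}

Observe that the proof never substitutes a product for a variable. Taking the product to be zero, we obtain the same statement for Lie algebras, which extends Iltyakov's theorem on finite-dimensional Lie algebras.

\subsection{Example}
The theorem is not confined to the varieties generated by finite-dimensional algebras. Let $\mathfrak g=\mathfrak{sl}_2\ltimes V$, where $V=U(\mathfrak{sl}_2)$ is the regular module, and let $P$ be the quotient of the Poisson algebra $\Sym(\mathfrak g)$ by the terms of degree larger than some $k\geq1$. The ideal generated by $V$ has finite codimension $c$, and a Poisson monomial with $k+1$ arguments in this ideal is zero. So $P$ satisfies the Capelli identities of order $c+k+1$. But the operators $\{-,p\}$ generate an associative algebra which satisfies no polynomial identity, since it contains $U(\mathfrak{sl}_2)$. So $P$ does not lie in the variety of a finite-dimensional Poisson algebra.

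\subsection{Multilinear forms}
Let $\mathfrak g$ be a Lie algebra and let $\xi_j:\mathfrak g^{\t k_j}\to\KK$ be finitely many multilinear forms, on which we make no invariance assumption. A \emph{relation} is a polynomial in the expressions $\xi_j(w_1,\ldots,w_{k_j})$, where the $w_i$ are Lie polynomials, which vanishes identically on $\mathfrak g$.

\begin{cor}
If $\mathfrak g$ is finite-dimensional, then all the relations, in any number of variables, are obtained from finitely many of them by substitutions of Lie polynomials, multiplications and linear combinations.
\end{cor}

\begin{proof}
The multilinear relations form an ideal of $\Sym\big(\bigoplus_j\Lie^{\t k_j}\big)$. The quotient has rank at most $\dim\mathfrak g$, so Theorem \ref{basis} applies.
\end{proof}

\section{Appendix 1: Combinatorics of the Capelli relation}

The Capelli relation allows one to move almost all the letters into a bounded number of arguments. It is a version, for left-normed monomials, of the pumping procedure of the associative theory, cf.\ \cite{BKR}.

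\begin{lemma}\label{concentration}
Let $M$ have rank at most $d$, let $f\in M[n]$, and let $w_1,\ldots,w_n$ be left-normed monomials on $X$. Then $f(w_1,\ldots,w_n)$ is a linear combination of elements $f(w'_1,\ldots,w'_n)$, where $w'_i$ is a left-normed monomial with the same first letter as $w_i$, and at most $d\,\#X$ of the $w'_i$ have length larger than $d$.
\end{lemma}

\begin{proof}
Suppose that more than $d\,\#X$ of the monomials have length larger than $d$. Then $d+1$ of these have the same first letter. We may call them $w_1,\ldots,w_{d+1}$, in order of weakly decreasing length. Write $w_i=p_i\cdot u_i$, where $p_i$ has length $i$. The lengths $\ell_i$ of the words $u_i$ are strictly decreasing.

By (C), our element is a linear combination of those obtained by replacing each $w_i$ with $p_{\sigma(i)}\cdot u_i$, for $\sigma\neq1$. The first letters and the total length are unchanged. By the rearrangement inequality,
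$$\sum_i(\sigma(i)+\ell_i)^2>\sum_i(i+\ell_i)^2 .$$
So the sum of the squares of the lengths increases strictly. Since it is bounded, the process stops.
\end{proof}

\section{Appendix 2: Operads without abelian ideals}

The following result belongs to the structure theory of algebras with Capelli identities developed by Razmyslov and Zubrilin \cite{Razmyslov,Zubrilin}. We give a direct proof of the form that we need.

\subsection{Two facts on associative rings}\label{rings}
The intersection of the prime ideals of an associative ring is locally nilpotent. In a prime ring, elements $a_1,\ldots,a_{d+1}$ are linearly dependent over the extended centroid, which is a field, if
$$\sum_\sigma\sgn(\sigma)\,a_{\sigma(1)}u_1a_{\sigma(2)}\cdots u_da_{\sigma(d+1)}=0$$
for all $u_1,\ldots,u_d$ in the ring \cite[\S2.3]{BMM}.

\begin{prop}\label{semiprime}
Let $\PP$ be a nonzero quotient of $\Lie$ of rank at most $d$, with no nonzero abelian ideal. Then $\PP$ is the quotient of $\Lie$ by the identities common to finitely many split simple Lie algebras.
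\end{prop}

\begin{proof}
Up to isomorphism, there are finitely many split simple Lie algebras over $\KK$ of dimension at most $d$ which are $\PP$-algebras. Let $\mathfrak r\subset\PP$ be the ideal of their common identities, and $\mathfrak r=\PP$ if there are none. We have to show that $\mathfrak r=0$. Since $\PP$ has no nonzero solvable ideal, it suffices to show that the $d$th derived ideal $\mathfrak r^{(d)}$ is zero.

Let $\#X=d$, let $L=\PP(X)$, and let $A\subset\End(L)$ be the algebra generated by the adjoint operators. Let $\mathfrak q$ be a prime ideal of $A$, and let $C$ be the extended centroid of $A/\mathfrak q$. Since $\PP$ has rank at most $d$, it follows from \ref{rings} that the image of $L$ spans a Lie algebra $\mathfrak g$ of dimension at most $d$ over $C$. It is a $\PP$-algebra. Over an algebraic closure of $C$, its quotient by the solvable radical is a product of scalar extensions of simple Lie algebras of our list. So the values of $\mathfrak r$ on $\mathfrak g$ lie in the radical, and $\mathfrak r^{(d)}$ vanishes on $\mathfrak g$. Thus the adjoint operators of the elements of $\mathfrak r^{(d)}(X)$ lie in every prime ideal of $A$. Any finite set of them generates a nilpotent algebra.

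Let $f\in\mathfrak r^{(d)}[n]$ and let $\mathfrak i$ be the ideal that it generates. The space $\mathfrak i(X)$ is spanned by the values of $f$ on left-normed monomials. Let $Z$ be the finite set of its values on monomials of length at most $d$. By Lemma \ref{concentration}, a left-normed bracket of $m$ values of $f$ is a linear combination of such brackets in which all but $d^2$ of the entries belong to $Z$. When $m$ is large each of these brackets contains a long run of consecutive entries in $Z$, so it is zero. Hence $\mathfrak i(X)$ is nilpotent, and by \ref{rank} so is $\mathfrak i$. Therefore $\mathfrak i=0$ and $f=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMM} K.I. Beidar, W.S. Martindale III, A.V. Mikhalev, Rings with Generalized Identities, Marcel Dekker, 1996.

\bibitem{DK} V. Dotsenko, A. Khoroshkin, Gr\"obner bases for operads, Duke Math. J. 153 (2010) 363--396.

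\bibitem{Drensky26} V. Drensky, Finite basis problem for varieties of algebraic systems, arXiv:2602.18805.

\bibitem{Farkas} D.R. Farkas, Poisson polynomial identities, Comm. Algebra 26 (1998) 401--416.

\bibitem{FarkasSnider} D.R. Farkas, R.L. Snider, Noetherian fixed rings, Pacific J. Math. 69 (1977) 347--353.

\bibitem{FKK} B. Feigin, A. Kanel-Belov, A. Khoroshkin, On finite dimensionality of homology of subalgebras of vector fields, preprint, 2022.

\bibitem{Fresse} B. Fresse, Modules over Operads and Functors, Lecture Notes in Math. 1967, Springer, 2009.

\bibitem{Iltyakov} A.V. Iltyakov, On finite basis of identities of Lie algebra representations, Nova J. Algebra Geom. 1 (1992) 207--259.

\bibitem{BKR} A. Kanel-Belov, Y. Karasik, L.H. Rowen, Computational Aspects of Polynomial Identities, Vol. I: Kemer's Theorems, 2nd ed., CRC Press, 2016.

\bibitem{Kaplansky} I. Kaplansky, An Introduction to Differential Algebra, Hermann, 1957.

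\bibitem{Kemer} A.R. Kemer, Finite basis property of identities of associative algebras, Algebra and Logic 26 (1987) 362--397.

\bibitem{MPR} S.P. Mishchenko, V.M. Petrogradsky, A. Regev, Poisson PI algebras, Trans. Amer. Math. Soc. 359 (2007) 4669--4694.

\bibitem{Procesi} C. Procesi, The invariant theory of $n\times n$ matrices, Adv. Math. 19 (1976) 306--381.

\bibitem{Razmyslov} Yu.P. Razmyslov, Identities of Algebras and Their Representations, Transl. Math. Monogr. 138, Amer. Math. Soc., 1994.

\bibitem{Rowen} L.H. Rowen, Polynomial Identities in Ring Theory, Academic Press, 1980.

\bibitem{SS} S.V. Sam, A. Snowden, Gr\"obner methods for representations of combinatorial categories, J. Amer. Math. Soc. 30 (2017) 159--203.

\bibitem{Shchigolev} V.V. Shchigolev, Finite basis property of $T$-spaces over fields of characteristic zero, Izv. Math. 65 (2001) 1041--1071.

\bibitem{Zubrilin} K.A. Zubrilin, Algebras satisfying Capelli identities, Sb. Math. 186 (1995) 359--370.

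\end{thebibliography}

\end{document}
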